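# Spatiotemporal chaos in the Kuramoto–Sivashinsky PDE with an arbitrarily small steady force

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove spatiotemporal chaos for the one-dimensional Kuramoto–Sivashinsky equation with suitable forces that are arbitrarily small, independent of time and periodic in space. Every array of zeros and ones on a space-time lattice is followed by a solution, and on periodic domains the topological entropy is at least proportional to the length. Both properties hold for an open set of forces. To this end we reverse time and reduce the equation, uniformly in the domain size, to a chain of ordinary differential equations that can be prescribed freely. The neutral mode caused by the conservation of mass is controlled by the chaotic motion itself. No computer assistance is used.

## 1 Introduction

This paper establishes spatiotemporal chaos in the Kuramoto–Sivashinsky partial differential equation (PDE)

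$$\partial_t u=-\partial_x^4u-\partial_x^2u-u\,\partial_xu+f(x),\qquad x\in\mathbb R,\tag{1}$$

for arbitrarily small periodic forces $f$. If $u$ is the slope of a flame front, a primitive of $f$ models a steady shear flow through the front. For $f=0$, simulations going back to [14] indicate that the chaos is *extensive*: on a domain of length $L$, its entropy is proportional to $L$. This is why (1) is a standard model of spatiotemporal chaos.

Rigorous results on the dynamics for $f=0$ mostly concern short domains and rely on validated numerics. Periodic orbits were obtained in [24, 8], and van den Berg and Queirolo [1] validated a Hopf bifurcation at which such orbits are born. Wilczak and Zgliczyński [23] proved symbolic dynamics for one period $L\approx18$. A counterpart for Kolmogorov flow was recently given by Cadiot [4]. Repeating these solutions periodically gives chaos on longer domains, but the entropy does not increase. The theory for large $L$ has concentrated on upper bounds, see [17, 11, 13]. To our knowledge, no lower bound on the entropy that grows with $L$ is known for (1), with or without a steady force.

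The closest results concern other equations. Mielke and Zelik [16] proved positive space-time entropy for a Swift–Hohenberg equation with forcing periodic in space and time. Turaev and Zelik [21] did so for a quintic Ginzburg–Landau equation with broken phase symmetry. Both place well separated solitons on a stable background, which leads to a weakly coupled lattice in the spirit of [3]. In (1) the zero state has a whole band of unstable modes, and there is a conservation law.

To state our result, let $\varepsilon>0$ and write

$$I_j(u)=\int_{j/\varepsilon}^{(j+1)/\varepsilon}u\,dx,\qquad \mathbf I_j(u)=\big(I_{5j+1}(u),\dots,I_{5j+4}(u)\big)\in\mathbb R^4 .$$

**Theorem 1.1.** *There are constants $C,\tau>0$ and disjoint compact sets $\mathcal K_0,\mathcal K_1\subset\mathbb R^4$ with the following property. Let $\ell\in2\pi\mathbb N$ be sufficiently large, and put $\varepsilon=5/\ell$ and $T=\tau\varepsilon^{-2}$. There is an $\ell$-periodic real trigonometric polynomial $f_\varepsilon$, with mean zero, frequencies in $[-2,2]$ and $\sup|f_\varepsilon|\le C\varepsilon$, such that the following holds for every force $f=f_\varepsilon+W'$ with $W$ smooth, $\ell$-periodic and $\sup|W|\le\varepsilon^3$.*

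*(a) For every array $\omega:\mathbb Z^2\to\{0,1\}$, equation (1) has a smooth solution on $\mathbb R^2$ with $|u|\le C\varepsilon$ and*

$$\mathbf I_j\big(u(kT,\cdot)\big)\in\mathcal K_{\omega(k,j)}\qquad\text{for all }(k,j)\in\mathbb Z^2 .$$

*(b) For every $L\in\ell\mathbb N$, the semiflow of (1) on $L$-periodic functions of mean zero has a compact invariant set with topological entropy*

$$h_{\rm top}\ \ge\ \frac{\log2}{5\tau}\,\varepsilon^3L .$$

The force does not depend on $L$, and it tends to zero with all its derivatives as $\varepsilon\to0$. Part (a) says that the symbols can be chosen independently in space and in time. We stress that the force is designed for the purpose, and that the case $f=0$ remains open.

We now outline the approach. Small solutions consist of a long wave and a carrier wave with wave number one. The long wave obeys a backward Burgers equation, so we reverse time and apply the Cole–Hopf transformation. The force then has three tasks. A long-wave component creates a row of deep wells, and in each well the height of the front is a slow variable. A component with wave number two removes the neutrality of the carrier. A component with wave number one lets the carrier transmit information between neighbouring wells. In this way we realize, up to a small error, *any* periodic chain

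$$\dot z_j=\Phi_j^+(z_{j+1}-z_j)+\Phi_j^-(z_{j-1}-z_j),\qquad j\in\mathbb Z.\tag{2}$$

We choose a chain made of uncoupled chaotic cells with five sites each.

The conservation law is the remaining difficulty. Because of it, (2) involves only differences. The height of a chaotic cell performs a random walk, so neighbouring cells drift apart and the reduction breaks down. We therefore use part of the symbols in each cell to steer its height back.

Several ideas are borrowed. Realizing prescribed vector fields in parabolic equations goes back to Poláčik [18], see also [22], and [9] for scalar equations with a nonlocal term. Envelope equations with a Galilean mode appear in [15], and resonant spatial forcing in [7]. The reduction to wells is the metastability of [10]. Steering a neutral direction with symbols is the mechanism of the blenders of Bonatti and Díaz [2].

In Section 2 we derive an exact envelope system for (1). Section 3 treats weakly coupled cells and constructs a suitable cell. The linear estimates are collected in Section 4, and the force is chosen in Section 5. Section 6 bounds the error terms, and Section 7 carries out the reduction to (2). Theorem 1.1 is proved in Section 8.

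## 2 The Kuramoto–Sivashinsky equation and the envelope system

### 2.1 The rescaled equation

Write $f=V'$ and set

$$s=-\varepsilon^2t,\qquad X=\varepsilon x,\qquad u=\varepsilon v .$$

We use $x$ and $X$ interchangeably. With $D_x=-\mathrm i\partial_x$, $D_X=-\mathrm i\partial_X$ and $\Lambda(k)=k^4-k^2$, equation (1) becomes

$$\varepsilon^2\partial_sv=\Lambda(D_x)v+\varepsilon\partial_x\big(\tfrac12v^2-\varepsilon^{-2}V\big).\tag{3}$$

Fix an even smooth function $\chi$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $K=\varepsilon^{-1/4}$, $\kappa=\varepsilon K$ and

$$S=\chi(D_X/K),\qquad \tilde S=\chi(D_X/2K),\qquad \zeta(k)=1-\sum_{j=-1}^{1}\chi\Big(\frac{k-j}{\kappa}\Big).$$

Then $S\tilde S=S$. We assume throughout that $6\kappa<1$.

The force depends on constants $\lambda,m\ge1$ and $c_0$, and on a smooth $5$-periodic complex function $g(X)$. They are chosen later, independently of $\varepsilon$. We set

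$$w_0(X)=e^{-\lambda\sin^2\pi X},\qquad V_0=2w_0''/w_0+c_0,\qquad V_1=2w_0g,$$

$$V=24m\varepsilon\sin2x+\varepsilon^2SV_0+2\varepsilon^2\,\mathrm{Re}\big(e^{\mathrm ix}SV_1\big)+W.\tag{4}$$

The force $f_\varepsilon=(V-W)'$ has the properties listed in Theorem 1.1.

### 2.2 The functional spaces

Let $C^0$ be the space of bounded uniformly continuous functions on $\mathbb R$, and $C^\alpha$ the Hölder spaces in the variable $X$, with norms $|\cdot|_\alpha$. Vectors and sequences always carry the maximum norm. For functions of $s\in\mathbb R$ and $\gamma\ge0$ we write

$$\|\varphi\|_{\gamma,\alpha}=\sup_se^{-\gamma|s|}|\varphi(s)|_\alpha,\qquad\|\varphi\|_\gamma=\|\varphi\|_{\gamma,0}.$$

The operators $S$ and $\tilde S$ are bounded on $C^\alpha$ uniformly in $K$, and

$$|\varphi-S\varphi|_0\le CK^{-1/2}|\varphi|_{1/2},\qquad|\partial_X^jS\varphi|_0+|\partial_X^j\tilde S\varphi|_0\le C_jK^j|\varphi|_0.\tag{5}$$

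A map is called *$\delta$-small* if both its supremum and its Lipschitz constant are at most $\delta$.

### 2.3 The envelope system

The unknowns are a positive function $\rho$, a complex function $b$ and a real function $q$. From these we form

$$w=w_0\rho,\quad H=2\log w,\quad\tilde w=e^{SH/2},\quad\tilde a=\tilde wb,\quad p=\partial_XSH,\quad a=S\tilde a,$$

$$v_0=p+2\,\mathrm{Re}(ae^{\mathrm ix})+4m\cos2x,\qquad v=v_0+q.\tag{6}$$

The nonlinearity and its resonant parts are

$$\begin{aligned}
\mathcal N&=\tfrac12v^2-4m^2-\varepsilon^{-2}(V-24m\varepsilon\sin2x),& r&=v_0q+\tfrac12q^2-\varepsilon^{-2}W,\\
n_0&=\tfrac12p^2+|a|^2-SV_0+r,& n_1&=pa+2m\bar a-SV_1+e^{-\mathrm ix}r .
\end{aligned}$$

We also introduce

$$\begin{aligned}
\Xi&=(\partial_X^2+\varepsilon^2\partial_X^4)SH+Sn_0,\\
\Omega&=\tilde S\big[\varepsilon D_Xn_1-\mathrm i\varepsilon^{-1}\big(\Lambda(1+\varepsilon D_X)-2\varepsilon D_X\big)\tilde a\big],\\
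e_0&=\tfrac12\big(p^2-(\partial_XH)^2\big)+|a|^2-w^2|b|^2+V_0-SV_0+r+\varepsilon^2\partial_X^4\tilde SH,\\
e_1&=\frac1{2\tilde w}\Big[p(a-\tilde a)+2m\overline{(a-\tilde a)}+\frac{\tilde w}{w}V_1-SV_1+e^{-\mathrm ix}r+\frac{\mathrm i\varepsilon}2\,\Xi\tilde a+\Omega\Big].
\end{aligned}\tag{7}$$

Each of these depends only on the values of $(\rho,b,q)$ at the same time $s$. With

$$\mathcal L=w_0^{-2}\partial_X(w_0^2\partial_X),\qquad\mathcal Db=\partial_Xb-\tfrac{\mathrm i\varepsilon}2\partial_sb-m\bar b,$$

the envelope system reads

$$\begin{cases}
\partial_s\rho=\mathcal L\rho+\tfrac12\big(w^2|b|^2-c_0+e_0\big)\rho,\\
\mathcal Db=-g/\rho+e_1,\\
\varepsilon^2\partial_sq=\Lambda(D_x)q+\varepsilon\partial_x\zeta(D_x)\mathcal N .
\end{cases}\tag{8}$$

**Lemma 2.1.** *Let $\rho,1/\rho,\partial_X\rho,b,q$ be bounded and continuous on $\mathbb R^2$, and let (8) hold in the sense of distributions. Then $u=\varepsilon v$ is a smooth solution of (1).*

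*Proof.* Expanding $v^2$ shows that

$$\chi(D_x/\kappa)\mathcal N=Sn_0,\qquad\chi\big((D_x-1)/\kappa\big)\mathcal N=e^{\mathrm ix}Sn_1,$$

because all other terms have frequencies outside the supports of these multipliers.

The chain rule, justified by mollifying $\rho$, turns the first equation of (8) into

$$\partial_sH=\partial_X^2H+\tfrac12(\partial_XH)^2+w^2|b|^2-V_0+e_0=\partial_X^2H+\varepsilon^2\partial_X^4\tilde SH+n_0 .$$

Applying $S$ gives $\partial_sSH=\Xi$, and therefore

$$\varepsilon^2\partial_sp=\Lambda(D_x)p+\varepsilon\partial_x\chi(D_x/\kappa)\mathcal N .$$

Next, $\partial_s\tilde w=\frac12\Xi\tilde w$ and $\partial_X\tilde w=\frac12p\tilde w$. The second equation of (8) and the definition of $e_1$ give

$$\varepsilon\partial_s\tilde a+2\mathrm i\partial_X\tilde a=2\mathrm i\tilde w\big(m\bar b-g/\rho+e_1\big)+\big(\tfrac12\varepsilon\Xi+\mathrm ip\big)\tilde a=\mathrm i(n_1+\Omega).$$

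Applying $S$ yields $\varepsilon\partial_sa=\varepsilon^{-1}\Lambda(1+\varepsilon D_X)a+\mathrm i(1+\varepsilon D_X)Sn_1$, that is,

$$\varepsilon^2\partial_s(ae^{\mathrm ix})=\Lambda(D_x)(ae^{\mathrm ix})+\varepsilon\partial_x\chi\big((D_x-1)/\kappa\big)\mathcal N .$$

Add the equations for $p$, for $ae^{\mathrm ix}$ and its conjugate, and for $q$. The multipliers sum to one, and since $\Lambda(2)=12$ the result is (3). A bounded distributional solution of (1) on $\mathbb R^2$ is smooth by parabolic regularity. □

**Remark 2.2.** If we drop $e_0$, $e_1$ and the term $\varepsilon\partial_sb$, then $b$ is an explicit integral of $g/\rho$. What remains is a scalar heat equation for $\rho$ with a nonlocal nonlinearity, which we can shape through $g$.

## 3 Symbolic dynamics in weakly coupled cells

### 3.1 Horseshoes with drift

Let $Z$ be a smooth, globally Lipschitz vector field on $\mathbb R^5$ that is invariant under translations along $\mathbf 1=(1,\dots,1)$. We denote its flow by $\varphi^s$. Write points of $[-1,1]^3$ as $(\alpha,\beta)$ with $\alpha\in\mathbb R$ and $\beta\in\mathbb R^2$.

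**Definition 3.1.** *$Z$ has a horseshoe with drift if the following hold.*

1. *There is a smooth map $\Sigma:[-1,1]^3\to\mathbb R^5$ such that the columns of $D\Sigma$, together with $Z(\Sigma)$ and $\mathbf 1$, span $\mathbb R^5$ at every point.*
2. *For $i=0,1$ there are Lipschitz functions $A_i,B_i,t_i>0,d_i$ of $(\beta,\bar\alpha)\in[-1,1]^3$ such that*
$$\varphi^{t_i}\big(\Sigma(A_i,\beta)\big)=\Sigma(\bar\alpha,B_i)+d_i\mathbf 1.\tag{9}$$
*The map $(A_i,B_i)$ takes values in $[-\frac12,\frac12]^3$ and has Lipschitz constant at most $\frac14$.*
3. *The values $t_i^*,d_i^*$ of $t_i,d_i$ at the unique solution of $\bar\alpha=A_i$, $\beta=B_i$ satisfy $d_0^*<0<d_1^*$.*

The two fixed points give periodic orbits $\Gamma_0,\Gamma_1$ in $\mathbb R^5/\mathbb R\mathbf 1$. They drift along $\mathbf 1$ in opposite directions, so they are disjoint.

**Theorem 3.2.** *Let $Z$ have a horseshoe with drift, and let $O_i$ be a closed neighbourhood of $\Gamma_i$. There are $\tau,R,\delta>0$ with the following property. For every $n\ge1$, every $\delta$-small map $G:[-R,R]^{5n}\to\mathbb R^{5n}$ and every $\omega:\mathbb Z\times\{1,\dots,n\}\to\{0,1\}$, the system*

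$$\dot z^j=Z(z^j)+G^j(z),\qquad j=1,\dots,n,$$

*has a solution $z:\mathbb R\to[-R,R]^{5n}$ with $z^j(k\tau)\in O_{\omega(k,j)}$ modulo $\mathbb R\mathbf 1$, for all $k$ and $j$.*

*Proof. Step 1: words.* For a word $\mathbf i=i_1\cdots i_N$ and data $(\beta_0,\alpha_N)$, the equations

$$\alpha_{k-1}=A_{i_k}(\beta_{k-1},\alpha_k),\qquad\beta_k=B_{i_k}(\beta_{k-1},\alpha_k),\qquad1\le k\le N,$$

have a unique solution, by contraction. For two sets of data, let $\Delta_k$ be the distance between the corresponding pairs $(\beta_{k-1},\alpha_k)$. For $1<k<N$ we have $\Delta_k\le\frac14\max(\Delta_{k-1},\Delta_{k+1})$, and at the two ends the data enter instead. Hence $\Delta_k$ is at most $4^{-\min(k-1,N-k)}$ times the distance between the data.

Put $A_{\mathbf i}=\alpha_0$ and $B_{\mathbf i}=\beta_N$, and let $t_{\mathbf i},d_{\mathbf i}$ be the sums of the $t_{i_k},d_{i_k}$. These satisfy item 2 of Definition 3.1. Moreover, $t_{\mathbf i}$ and $d_{\mathbf i}$ have a Lipschitz constant $L_0\ge1$ that does not depend on the word.

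The same estimate shows that inside a run of equal letters $i$, the orbit is exponentially close to $\Gamma_i$ away from the ends of the run. For words $\mathbf i=i^N(i')^{N'}$ it follows that

$$|t_{\mathbf i}-Nt_i^*-N't_{i'}^*|\le C_0,\qquad|d_{\mathbf i}-Nd_i^*-N'd_{i'}^*|\le C_0,\tag{10}$$

with $C_0$ independent of $N$ and $N'$.

*Step 2: coordinates.* The map $\Psi(\alpha,\beta,\phi,\theta)=\varphi^\phi(\Sigma(\alpha,\beta))+\theta\mathbf 1$ is a local diffeomorphism, and

$$\varphi^\tau\Psi(A_{\mathbf i},\beta,\phi,\theta)=\Psi(\bar\alpha,B_{\mathbf i},\phi+\tau-t_{\mathbf i},\theta+d_{\mathbf i}).\tag{11}$$

Let $t^*=\max(t_0^*,t_1^*)$ and $C_1=2L_0+C_0+t^*+1$. Fix $N$ large and put $s_*=\frac12N\min(t_0^*,t_1^*)$. By Step 1, for every word starting with $i^N$ and every $|\phi|\le C_1$, the point $\varphi^{s_*}\Psi(A_{\mathbf i},\beta,\phi,\theta)$ lies in a fixed compact subset of the interior of $O_i$.

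Next fix $\tau>s_*$ large. By (10), every word $i^N(i')^{N'}$ with $|\tau-Nt_i^*-N't_{i'}^*|\le C_1+t^*$ has the following properties: $d_{\mathbf i}$ has the sign of $d_{i'}^*$, and $1\le|d_{\mathbf i}|\le C_2$ for some constant $C_2$. Put $\Theta=C_2+2L_0+1$. Choose $R$ so that all orbit segments of length $\tau$ starting at points $\Psi(\alpha,\beta,\phi,\theta)$ with $|\phi|\le C_1$ and $|\theta|\le\Theta$ stay in $[1-R,R-1]^5$.

*Step 3: graphs.* An *admissible graph* is a map $\alpha\mapsto(\beta,\phi,\theta)$ on $[-\frac34,\frac34]^n$, with one component for each cell, such that

$$|\beta|\le\tfrac34,\quad|\phi|\le C_1,\quad|\theta|\le\Theta,\qquad\mathrm{Lip}\,\beta\le1,\quad\mathrm{Lip}(\phi,\theta)\le2L_0 .$$

We place it in $\mathbb R^{5n}$ by applying $\Psi$ in each cell.

Suppose that a letter $i$ is prescribed in each cell. In cell $j$ we use the word $\mathbf i^j=i^N(i')^{N'}$, chosen as follows. We take $i'=0$ if $\theta^j(0)\ge0$ and $i'=1$ otherwise. We take $N'$ with $|\phi^j(0)+\tau-Nt_i^*-N't_{i'}^*|\le t^*$.

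For $\tilde\alpha\in[-\frac78,\frac78]^n$, the equations $\alpha^j=A_{\mathbf i^j}(\beta^j(\alpha),\tilde\alpha^j)$ have a unique solution $\alpha$, and it has Lipschitz constant at most $\frac14$ in $\tilde\alpha$. By (11), the uncoupled time-$\tau$ map sends this point of the graph to a point with coordinates $(\tilde\alpha,\tilde\beta,\tilde\phi,\tilde\theta)$. On the graph, $\phi$ and $\theta$ differ from their values at $\alpha=0$ by at most $2L_0$. Our choice of words therefore gives

$$|\tilde\beta|\le\tfrac12,\quad|\tilde\phi|\le C_1-1,\quad|\tilde\theta|\le\Theta-1,\qquad\mathrm{Lip}\,\tilde\beta\le\tfrac14,\quad\mathrm{Lip}(\tilde\phi,\tilde\theta)\le\tfrac32L_0 .$$

For instance, if $\theta^j(0)\ge0$, then $-2L_0\le\theta^j\le\Theta$ and $-C_2\le d_{\mathbf i^j}\le-1$.

By Gronwall's inequality in the maximum norm, the coupled and uncoupled flows differ on $[0,\tau]$ by a $C\delta$-small map, with $C$ independent of $n$. We invert $\Psi$ locally in each cell. The coupled image then has coordinates $(\tilde\alpha,\tilde\beta,\tilde\phi,\tilde\theta)+\mathsf e(\tilde\alpha)$, where $\mathsf e$ is $C'\delta$-small.

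For small $\delta$, the equation $\bar\alpha=\tilde\alpha+\mathsf e_\alpha(\tilde\alpha)$ can be solved by contraction for every $\bar\alpha\in[-\frac34,\frac34]^n$, and $\tilde\alpha$ has Lipschitz constant $1+O(\delta)$ in $\bar\alpha$. Hence a compact part of the given graph is mapped onto a new admissible graph. The orbits involved stay in $[-R,R]^{5n}$, and at time $s_*$ each cell lies in the prescribed set $O_i$.

*Step 4: iteration.* Start at time $-k_0\tau-s_*$ with the graph $(\beta,\phi,\theta)=0$, and repeat Step 3 with the letters $\omega(k,j)$, $k\ge-k_0$. The initial points that survive form a decreasing sequence of nonempty compact sets. This gives a solution with the required property for $k\ge-k_0$. Now let $k_0\to\infty$ and use compactness. □

### 3.2 A chaotic cell

**Proposition 3.3.** *There are smooth functions $\Phi_j^\pm$, $j=1,\dots,5$, with $\Phi_1^-=\Phi_5^+=0$, for which the five equations (2) have a horseshoe with drift.*

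*Proof.* Put $\xi_j=z_j-z_{j+1}$ and $Q(\xi)=\xi+\nu\big(\xi-\xi^3/(3\mu^2)\big)$. Let $\psi\ge0$ be smooth, zero on $[-\frac12,\frac12]$ and positive outside $(-1,1)$. Consider

$$\dot z_1=Q(\xi_1),\quad\dot z_2=\tfrac12Q(\xi_1)+\xi_2,\quad\dot z_3=\tfrac32\xi_2+\iota\psi(\xi_3),\quad\dot z_4=\xi_3+\xi_4^3,\quad\dot z_5=\xi_4^3-\xi_4 .$$

This system has the form (2). We choose the small positive parameters in the order $\nu,\mu,\iota$.

First let $\iota=0$. The pair $(\xi_1,\xi_2)$ is then autonomous, and $y=\xi_1/\mu$ satisfies

$$\ddot y+\tfrac14y=\nu\Big[\tfrac12(1-y^2)\dot y-\tfrac14\big(y-\tfrac13y^3\big)\Big].$$

The average change of energy along $y=\varrho\cos(s/2)$ is a positive multiple of $\nu\varrho^2(4-\varrho^2)$. By averaging [12, Ch. 4], there is an attracting hyperbolic limit cycle for small $\nu$. On it, $\xi_2/\mu$ is close in $C^1$ to $\cos(s/2)+\sin(s/2)$, over one period.

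The other two differences satisfy

$$\xi_3=\dot\xi_4-\xi_4,\qquad\ddot\xi_4-\xi_4+\xi_4^3=\tfrac32\xi_2 .$$

On the limit cycle this is Duffing's equation with a periodic force of size $\mu$. Its Melnikov function along the homoclinic orbit $\sqrt2\,\mathrm{sech}\,s$ tends, as $\nu\to0$, to a nonzero multiple of the derivative of $\cos(s/2)+\sin(s/2)$. Here we use that $\int\mathrm{sech}\,s\cos(s/2)\,ds\ne0$. So the Melnikov function has simple zeros for small $\nu$.

By Melnikov's theorem [12, §4.5], for small $\mu$ there is a hyperbolic periodic orbit with $\xi_3=O(\mu)$ and a transversal homoclinic orbit to it. The latter passes close to $\xi_3=-\sqrt2$. The direction transverse to the limit cycle is attracting, so it belongs to the stable manifold, and the intersection is transversal in $\mathbb R^4$ as well.

We now use the Smale–Shilnikov theorem [19] in the following form. Take a section through a point of the homoclinic orbit, with coordinates in which the stable manifold is $\{\alpha=0\}$ and the unstable manifold is $\{\beta=0\}$. Rescale a small box to $[-1,1]^3$. For every large $k$ there is a branch of the return map that follows the homoclinic orbit once, taking $k$ turns in total. It is given by $\alpha=A^{(k)}(\beta,\bar\alpha)$ and $\bar\beta=B^{(k)}(\beta,\bar\alpha)$, where $A^{(k)},B^{(k)}\to0$ in $C^1$.

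On the periodic orbit of the $k$-th branch, $\int\psi(\xi_3)\,ds$ is positive and bounded in $k$, whereas the period tends to infinity. We can therefore pick two branches with large $k$ on whose periodic orbits $\psi(\xi_3)$ has different averages. By the implicit function theorem, the branches and this property persist for small $\iota>0$.

The linear form $\theta=3z_1-6z_2+4z_3$ satisfies $\theta(\mathbf 1)=1$ and $\dot\theta=4\iota\psi(\xi_3)$. Thus the two periodic orbits drift along $\mathbf 1$ at different speeds. Subtracting the same constant from all five equations makes these speeds opposite in sign. Finally, we lift the section to $\{\theta=0\}$, and we cut off the nonlinear functions outside the range visited by the two branches. □

## 4 Linear operators

From here on, $C$ denotes constants independent of $\lambda,\varepsilon$ and the weight $\gamma$. Constants $C_\lambda$ may depend on $\lambda$ and $\gamma$, but not on $\varepsilon$. We always take $\varepsilon$ small in terms of all other parameters.

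### 4.1 The nonresonant modes

**Lemma 4.1.** *For bounded continuous $\mathcal N:\mathbb R\to C^0$, the third equation of (8) has a solution $q=\mathcal R\mathcal N$. The operator $\mathcal R$ is linear and commutes with translations, and $\|\mathcal R\mathcal N\|_\gamma\le C\varepsilon^{1/4}\|\mathcal N\|_\gamma$.*

*Proof.* Split $\zeta$ into smooth pieces $\zeta_j$, each supported in an interval whose length and distance to $\{0,\pm1\}$ are comparable to a dyadic number $\varrho_j\gtrsim\kappa$. On this interval $\Lambda$ has one sign, $|\Lambda|\asymp\Lambda_j$, $|\Lambda'|\lesssim\Lambda_j/\varrho_j$ and $|k|\lesssim k_j$. The pair $(k_j,\Lambda_j)$ equals $(\varrho_j,\varrho_j^2)$ near $0$, $(1,\varrho_j)$ near $\pm1$, and $(\varrho_j,\varrho_j^4)$ near infinity.

The kernel of a multiplier $\mathsf m$ has $L^1$ norm at most $C\|\mathsf m\|_{L^2}^{1/2}\|\mathsf m'\|_{L^2}^{1/2}$. So for $\sigma\Lambda<0$, the multiplier $k\zeta_j(k)e^{\sigma\Lambda(k)}$ has norm at most $Ck_je^{-c\Lambda_j|\sigma|}$ on $C^0$.

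Integrate from $s=-\infty$ for the pieces with $\Lambda<0$, and from $s=+\infty$ for the others. The decay rate in $s$ is at least $c\kappa^2/\varepsilon^2=cK^2$, which exceeds $2\gamma$. The total norm is at most $C\varepsilon\sum_jk_j/\Lambda_j\le C\varepsilon/\kappa=C\varepsilon^{1/4}$. □

### 4.2 The carrier wave

We shall choose $g$ such that

$$|g|\le C\lambda,\qquad\int_j^{j+1}|g|\,dX\le C,\qquad\mathrm{dist}\big(X,\mathbb Z+\tfrac12\big)\le\tfrac18\ \text{ on supp}\,g.\tag{12}$$

Put $h(\sigma)=|\sigma|^{-1/2}e^{-|\sigma|/4}$.

**Lemma 4.2.** *$\mathcal D$ has a real-linear right inverse $\mathcal G$ that commutes with translations and satisfies $\|\mathcal G\varphi\|_{\gamma,1/2}\le C\|\varphi\|_\gamma$. If $\varphi$ does not depend on $s$, then*

$$\mathcal G\varphi(X)=-\int_X^\infty e^{-m(Y-X)}\mathrm{Re}\,\varphi\,dY+\mathrm i\int_{-\infty}^Xe^{-m(X-Y)}\mathrm{Im}\,\varphi\,dY.\tag{13}$$

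*If $g$ satisfies (12), then*

$$\big|w_0\,\mathcal G(g\varphi)(s)\big|_0\le C\int_{\mathbb R}h(\sigma)\,\big|\varphi(s+\tfrac12\varepsilon\sigma)\big|_0\,d\sigma.\tag{14}$$

*Proof.* In the variable $\sigma=2s/\varepsilon$ we have $\mathcal Db=(\partial_X-\mathrm i\partial_\sigma)b-m\bar b$. With $\mathcal D'b=(\partial_X+\mathrm i\partial_\sigma)b+m\bar b$ one finds $\mathcal D\mathcal D'=\Delta-m^2$. We set $\mathcal G=\mathcal D'(\Delta-m^2)^{-1}$.

The kernels of $\mathcal G$ are built from a Bessel function and its gradient. At distance $\varrho$ from the origin they are bounded by $C\varrho^{-1}e^{-\varrho/2}$, and their gradients by $C\varrho^{-2}e^{-\varrho/2}$. This gives the Hölder bound. Formula (13) is the unique bounded solution of $b'-m\bar b=\varphi$.

The kernels are also bounded by $Ch(\sigma)h(X)$. So (14) follows once we know that $w_0\,(h*|g|)\le C$. If $\mathrm{dist}(X,\mathbb Z)\le\frac14$, then $X$ has distance at least $\frac18$ from the support of $g$, and the integral bound in (12) applies. Otherwise $w_0\le e^{-\lambda/2}$ and $h*|g|\le C\lambda$. □

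### 4.3 Diffusion between deep wells

The operator $\mathcal L$ generates an analytic Markov semigroup on $C^0$. Its norm from $C^0$ to $C^{3/2}$ is at most $C_\lambda s^{-3/4}$ for $s\le1$.

Let $\pi_j$ be the probability measure on $[j-\frac12,j+\frac12]$ with density proportional to $w_0^2$. Let $\vartheta_j$ be the continuous function with $\vartheta_j(k)=\delta_{jk}$ for $k\in\mathbb Z$ and $\mathcal L\vartheta_j=0$ between the integers. On $[j,j+1]$ we have

$$\vartheta_j(X)=1-\vartheta_{j+1}(X)=\int_X^{j+1}w_0^{-2}\Big/\int_j^{j+1}w_0^{-2}.$$

As $\lambda\to\infty$, the measure $\pi_j$ concentrates at $j$. The function $\vartheta_j$ tends to the indicator of $(j-\frac12,j+\frac12)$, uniformly away from the end points, and $|\vartheta_j'|\le C\sqrt\lambda$. Define

$$J:\ell^\infty\to C^0,\quad Jy=\sum_jy_j\vartheta_j,\qquad\qquad E:C^0\to\ell^\infty,\quad(E\varphi)_j=\int\varphi\,d\pi_j .$$

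Both have norm one, and $\|EJ-1\|\to0$.

**Lemma 4.3.** *For every $s_0>0$, $\|e^{s\mathcal L}-JE\|\to0$ as $\lambda\to\infty$, uniformly in $s\in[s_0,2]$.*

*Proof.* Consider the diffusion generated by $\mathcal L$. From any starting point $X$, its expected time to reach $\mathbb Z$ is at most

$$\int_0^{1/2}\!\!\int_Y^{1/2}\frac{w_0(Y')^2}{w_0(Y)^2}\,dY'\,dY,$$

which tends to zero by dominated convergence. It first reaches $\mathbb Z$ at $j$ with probability $\vartheta_j(X)$. By the strong Markov property, it remains to show that the diffusion started at $j$ has a law close to $\pi_j$ in total variation, uniformly for times in $[s_0/2,2]$.

Its expected exit time from $(j-\frac12,j+\frac12)$ is $\int_0^{1/2}\int_0^Yw_0(Y')^2w_0(Y)^{-2}\,dY'dY$, which tends to infinity. Let $P$ be its probability of exiting before time $2$. By symmetry about $j$, this probability is at least $P$ for every other starting point in the interval. Hence the expected exit time is at most $2/P$, and $P\to0$. We may therefore replace the process by the diffusion reflected at $j\pm\frac12$, whose invariant law is $\pi_j$.

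Run an independent stationary copy of the reflected process. The distances of the two copies from $j$ coincide at some moment no later than the first visit of the stationary copy to $j$. This time tends to zero in probability, by the first estimate. Both laws are symmetric about $j$, so coupling the distances proves the claim. □

**Lemma 4.4.** *For large $\lambda$ there are a projection $\Pi=J_\lambda E_\lambda$ on $C^0$ commuting with $e^{s\mathcal L}$, an operator $M$ on $\ell^\infty$ and a number $\Gamma$, such that $E_\lambda J_\lambda=1$ and*

$$e^{s\mathcal L}J_\lambda=J_\lambda e^{sM},\qquad\|e^{s\mathcal L}(1-\Pi)\|\le Ce^{-\Gamma s}.$$

*As $\lambda\to\infty$ we have $\|J_\lambda-J\|+\|E_\lambda-E\|+\|M\|\to0$ and $\Gamma\to\infty$. The operator $J_\lambda$ is bounded from $\ell^\infty$ to $C^{3/2}$, and all these operators commute with integer shifts.*

*Proof.* The projection $\Pi_0=J(EJ)^{-1}E$ differs from $JE$ by $o(1)$. By Lemma 4.3, the Riesz projection $\Pi$ of $e^{\mathcal L}$ for the circle $|z-1|=\frac12$ is well defined, and $\|\Pi-\Pi_0\|\to0$. Hence $J_\lambda=\Pi J$ is an isomorphism onto the range of $\Pi$. We put $E_\lambda=(EJ_\lambda)^{-1}E\Pi$.

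For every fixed $s_0$ we have $\|e^{s_0\mathcal L}(1-\Pi)\|\le e^{-1}$ for large $\lambda$. This gives the decay estimate with $\Gamma=1/s_0$.

The semigroup $T_s=E_\lambda e^{s\mathcal L}J_\lambda$ tends to the identity uniformly for $s\in[1,2]$. Since $T_s=T_{1+s}T_1^{-1}$, it is norm continuous, and the convergence also holds on $[0,1]$. Its generator $M=(T_1-1)\big(\int_0^1T_s\,ds\big)^{-1}$ therefore tends to zero. Finally, $J_\lambda=e^{\mathcal L}J_\lambda T_1^{-1}$ maps into $C^{3/2}$. □

## 5 Construction of the force

For a positive function $\rho(X)$, put

$$b^\circ[\rho]=-\mathcal G(g/\rho),\qquad F^\circ(\rho)=\tfrac12\big(w_0^2\rho^2|b^\circ[\rho]|^2-c_0\big)\rho .$$

By (13), these do not depend on $\varepsilon$. The equation $\dot y=EF^\circ(Jy)$ is the expected slow dynamics. We choose $g$ so that it becomes (2) in the variables $z_j=\log y_j$.

**Lemma 5.1.** *Let $\Phi_j^\pm$ be smooth and $5$-periodic in $j$, and let $R,\delta>0$. There are $c_0$, $m$ and, for every large $\lambda$, a smooth $5$-periodic $g$ satisfying (12), such that*

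$$e^{-z_j}\big(EF^\circ(Je^z)\big)_j-\Phi_j^+(z_{j+1}-z_j)-\Phi_j^-(z_{j-1}-z_j),\qquad j\in\mathbb Z,$$

*is a $\delta/2$-small map from $[-R,R]^{\mathbb Z}$ to $\ell^\infty$.*

*Proof.* Choose $c_0$ so that $\Phi_j^\pm+c_0/4>0$ on $[-2R,2R]$. On the interval $[e^{-2R},e^{2R}]$ define

$$U_j^\pm(\varrho)=\Big(2\sqrt2\,\big(\Phi_j^\pm(\log\varrho)+c_0/4\big)\Big)^{1/2}.$$

The functions $\varrho\mapsto(\beta+(1-\beta)\varrho)^{-1}$ with $0<\beta<1$ span a dense subspace of $C^1$ on this interval. Indeed, differentiating in $\beta$ and letting $\beta\to1$ shows that their closed span contains all powers of $\varrho-1$. So we can approximate $U_j^\pm$ in $C^1$, as well as we like, by finite sums

$$\tilde U_j^\pm(\varrho)=\sum_l\frac{c_{jl}^\pm}{\beta_l+(1-\beta_l)\varrho},$$

with real coefficients that are $5$-periodic in $j$.

Let $Y_{jl}^\pm$ be the point between $j$ and $j\pm1$ at which $\vartheta_j=\beta_l$. It tends to $j\pm\frac12$ as $\lambda\to\infty$. Let $\varsigma\ge0$ be a smooth compactly supported function with integral one, and set

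$$g(X)=e^{m/2}\lambda\sum_{j,l}\Big[c_{jl}^+\,\varsigma\big(\lambda(X-Y_{jl}^+)\big)+\mathrm i\,c_{jl}^-\,\varsigma\big(\lambda(X-Y_{jl}^-)\big)\Big].$$

This satisfies (12) for large $\lambda$.

Let $y=e^z$. On the bump at $Y_{jl}^\pm$ we have $\vartheta_j=\beta_l+O(\lambda^{-1/2})$, so there $Jy$ tends to $\beta_ly_j+(1-\beta_l)y_{j\pm1}$. By (13), as $\lambda\to\infty$ and $X\to j$,

$$y_j\,b^\circ[Jy](X)\ \to\ \tilde U_j^+(y_{j+1}/y_j)-\mathrm i\,\tilde U_j^-(y_{j-1}/y_j)+O(e^{-m}).$$

The last term comes from the more distant bumps, and its constant depends only on $R$ and the coefficients. The convergence and the error bound hold in $C^1$ with respect to $y\in\ell^\infty$, uniformly in $j$.

The function $b^\circ[Jy]$ and its derivative in $y$ are bounded uniformly in $X$ and $\lambda$. The measure $\pi_j$ concentrates at $j$, and $\int w_0^2\,d\pi_j\to2^{-1/2}$ by Laplace's method. Hence, in $C^1$,

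$$y_j^{-1}\big(EF^\circ(Jy)\big)_j\ \to\ \frac{(\tilde U_j^+)^2+(\tilde U_j^-)^2}{2\sqrt2}-\frac{c_0}2+O(e^{-m}).$$

With $U_j^\pm$ in place of $\tilde U_j^\pm$, the main term equals $\Phi_j^++\Phi_j^-$. It remains to choose first the approximations, then $m$, and then $\lambda$. □

## 6 Bounds for the error terms

Put $\eta=\varepsilon^{1/16}$, so that $K^{-1/2}=\eta^2$. We write $\Delta$ for the difference of a quantity at two arguments.

**Lemma 6.1.** *Let $|\rho|_{3/2}+|1/\rho|_0+|b|_{1/2}\le C_\lambda$, $|q|_0\le\eta^2$ and $|W|\le\varepsilon^3$. Then, with another constant $C_\lambda$,*

$$\begin{aligned}
&|e_0|_0+|e_1|_0\le C_\lambda\eta^2,\qquad|\mathcal N|_0\le C_\lambda,\\
&|\Delta e_0|_0+|\Delta e_1|_0\le C_\lambda\big(\eta^2|\Delta\rho|_{3/2}+\eta^2|\Delta b|_{1/2}+|\Delta q|_0\big),\\
&|\Delta\mathcal N|_0\le C_\lambda\big(|\Delta\rho|_{3/2}+|\Delta b|_{1/2}+|\Delta q|_0\big).
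\end{aligned}$$

*Proof.* The maps $(\rho,b)\mapsto H,w,\tilde w,1/\tilde w\in C^{3/2}$ and $(\rho,b)\mapsto\tilde a,a,p\in C^{1/2}$ are bounded and Lipschitz, uniformly in $\varepsilon$. This proves the claims for $\mathcal N$.

By (5), the differences

$$p-\partial_XH,\qquad a-\tilde a,\qquad\tilde w/w-1=e^{(SH-H)/2}-1,\qquad V_0-SV_0,\qquad V_1-SV_1$$

are $C_\lambda\eta^2$-small maps into $C^0$.

Since $\varepsilon^{-1}(\Lambda(1+\varepsilon D_X)-2\varepsilon D_X)=5\varepsilon D_X^2+4\varepsilon^2D_X^3+\varepsilon^3D_X^4$, the bound (5) also shows that $\Omega$, $\varepsilon\Xi$ and $\varepsilon^2\partial_X^4\tilde SH$ are $C_\lambda\varepsilon K^2$-small. Here $\varepsilon K^2=\varepsilon^{1/2}$.

Finally, $|r|_0\le C_\lambda\eta^2$ and $|\Delta r|_0\le\eta^2|\Delta v_0|_0+C_\lambda|\Delta q|_0$. Write $|a|^2-w^2|b|^2=(|a|^2-|\tilde a|^2)+(\tilde w^2-w^2)|b|^2$. Then $e_0$ and $e_1$ are sums of terms, each of which is one of these small quantities times a bounded Lipschitz factor. □

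## 7 Reduction to the chain

**Theorem 7.1.** *Let $\Phi_j^\pm$ be smooth and $5$-periodic in $j$, and let $R,\delta>0$. The parameters $c_0,m,\lambda,g$ in (4) can be chosen such that the following holds for all large $\ell=5/\varepsilon\in2\pi\mathbb N$ and all smooth $\ell$-periodic $W$ with $|W|\le\varepsilon^3$.*

*There is a $\delta$-small map $G:[-R,R]^{\mathbb Z}\to\ell^\infty$ that commutes with the shift by $5$. Every solution $z:\mathbb R\to[-R,R]^{\mathbb Z}$ of*

$$\dot z_j=\Phi_j^+(z_{j+1}-z_j)+\Phi_j^-(z_{j-1}-z_j)+G_j(z)\tag{15}$$

*gives a smooth solution $u$ of (1) on $\mathbb R^2$, with $|u|\le C_\lambda\varepsilon$ and*

$$\big|I_j(u(t,\cdot))-2(z_{j+1}-z_j)(-\varepsilon^2t)\big|\le\delta\qquad\text{for all }j,t.\tag{16}$$

*If $z$ is $5n$-periodic in $j$, then $u$ is $n\ell$-periodic and has mean zero.*

*Proof.* Take $c_0,m,g$ from Lemma 5.1. The remaining parameters are chosen in the order $\gamma,\lambda,\varepsilon$, with $\gamma\ge2$, $\|M\|\le1$ and $\Gamma\ge2\gamma$.

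*Step 1: the fixed point problem.* Let $y\mapsto\hat y$ act on each coordinate by a smooth cutoff. It is the identity on $[e^{-R},e^R]$, takes values in $[e^{-R-1},e^{R+1}]$, and has bounded derivatives.

The unknown is a continuous map $\mathbf U=(F,e,q)$ from $\mathbb R$ to $(C^0)^3$, with $F$ and $q$ real, such that

$$\|F\|_0\le C_*,\qquad\|e\|_0\le\eta,\qquad\|q\|_0\le\eta^2.\tag{17}$$

This set is complete for the norm $|\!|\!|\mathbf U|\!|\!|=\max(\|F\|_\gamma,\eta^{-1}\|e\|_\gamma,\eta^{-2}\|q\|_\gamma)$. Given $y^\circ\in\ell^\infty$ and $\mathbf U$, define

$$\begin{aligned}
&\dot y=My+E_\lambda F,\qquad y(0)=y^\circ,\\
&\rho(s)=J_\lambda\hat y(s)+\int_{-\infty}^se^{(s-s')\mathcal L}(1-\Pi)F(s')\,ds',\\
&b=\mathcal G(-g/\rho+e).
\end{aligned}\tag{18}$$

With $e_0,e_1,\mathcal N$ evaluated at $(\rho,b,q)$, the image of $\mathbf U$ is

$$F^+=\tfrac12\big(\rho^2|w_0b|^2-c_0+e_0\big)\rho,\qquad e^+=e_1,\qquad q^+=\mathcal R\mathcal N .$$

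*Step 2: invariance.* By Lemma 4.4, $\|\rho-J\hat y\|_0\to0$ as $\lambda\to\infty$, for any fixed $C_*$. Hence $e^{-R-2}\le\rho\le e^{R+2}$ for large $\lambda$. By (14), $\|w_0b\|_0\le C$, where $C$ does not depend on $C_*$.

Smoothing and Lemma 4.2 give $\|\rho\|_{0,3/2}+\|b\|_{0,1/2}\le C_\lambda$. In particular, by interpolation, $\rho$ is continuous in $s$ with values in $C^1$, so that the image of $\mathbf U$ is continuous.

Lemmas 6.1 and 4.1 now yield

$$\|F^+\|_0\le C+C_\lambda\eta^2,\qquad\|e^+\|_0\le C_\lambda\eta^2,\qquad\|q^+\|_0\le C_\lambda\eta^4 .$$

So (17) is preserved if $C_*=C+1$ and $\varepsilon$ is small.

*Step 3: contraction.* For two sets of data, (18) and Lemmas 4.2 and 4.4 give

$$\begin{aligned}
\|\Delta y\|_\gamma+\|\Delta\rho\|_\gamma&\le C\big(|\Delta y^\circ|+\gamma^{-1}\|\Delta F\|_\gamma\big),\\
\|w_0\Delta b\|_\gamma&\le C\big(\|\Delta\rho\|_\gamma+\|\Delta e\|_\gamma\big),\\
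\|\Delta\rho\|_{\gamma,3/2}+\|\Delta b\|_{\gamma,1/2}&\le C_\lambda\big(|\Delta y^\circ|+|\!|\!|\Delta\mathbf U|\!|\!|\big).
\end{aligned}$$

Put $d=|\Delta y^\circ|+|\!|\!|\Delta\mathbf U|\!|\!|$. By Lemmas 6.1 and 4.1,

$$\|\Delta F^+\|_\gamma\le C|\Delta y^\circ|+C\gamma^{-1}|\!|\!|\Delta\mathbf U|\!|\!|+C_\lambda\eta d,\qquad\|\Delta e^+\|_\gamma\le C_\lambda\eta^2d,\qquad\|\Delta q^+\|_\gamma\le C_\lambda\eta^4d .$$

Fix $\gamma\ge4C$. For small $\varepsilon$, the map is a contraction with constant $\frac12$. Its fixed point $\mathbf U[y^\circ]$ is Lipschitz in $y^\circ$, with a constant independent of $\lambda$ and $\varepsilon$.

*Step 4: the reduced equation.* A time translate of a fixed point satisfies (17) and is the fixed point for the datum $y(s)$. By uniqueness, $y$ solves

$$\dot y=\mathcal Y(y),\qquad\mathcal Y(y^\circ)=My^\circ+E_\lambda F[y^\circ](0).$$

The field $\mathcal Y$ is globally Lipschitz, so every solution of this equation arises from a fixed point.

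Suppose that such a solution stays in the box $[e^{-R},e^R]^{\mathbb Z}$. Then $\hat y=y$, and (18) gives $\partial_s\rho=\mathcal L\rho+F$. Thus $(\rho,b,q)$ solves (8), and Lemma 2.1 provides $u$.

Since $\ell\in2\pi\mathbb N$, the whole construction commutes with the shift $X\mapsto X+5$. Hence so does $\mathcal Y$, and periodic $y$ give periodic $u$. No term in (6) has a zero Fourier mode, so periodic $u$ have mean zero.

*Step 5: identification of $\mathcal Y$.* Write $o(1)$ for a function of $y^\circ$ in the box that is $\delta'$-small, where $\delta'$ can be made arbitrarily small by taking $\lambda$ large and then $\varepsilon$ small. For functions of $s$, the supremum is measured in $\|\cdot\|_0$ and the Lipschitz constant in $\|\cdot\|_\gamma$.

Lemma 4.4 and Step 3 give $\rho=J\hat y+o(1)$ and $e_0,e=o(1)$. By (14),

$$w_0b=-w_0\,\mathcal G(g/J\hat y)+o(1).$$

Since $\dot y=\mathcal Y(y)$, the map $y^\circ\mapsto1/J\hat y(s)-1/Jy^\circ$ is $C|s|e^{(\gamma+1)|s|}$-small. By (14) again, freezing $\hat y$ at $s=0$ changes $w_0b(0)$ by a $C\varepsilon$-small term. Therefore $w_0b(0)=w_0b^\circ[Jy^\circ]+o(1)$, and

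$$\mathcal Y(y^\circ)=EF^\circ(Jy^\circ)+o(1).$$

By Lemma 5.1, the equation for $z=\log y$ has the form (15) with a $\delta$-small $G$.

*Step 6: the integrals.* We have $I_j(u)=\int_j^{j+1}v\,dX$. The term $p$ in (6) contributes $SH(j+1)-SH(j)$. Here $SH(j)=2\log\rho(j)+O(C_\lambda\eta^2)$, and $\rho(j)-y_j\to0$ uniformly as $\lambda\to\infty$. The oscillatory terms contribute $O(C_\lambda\varepsilon K)$, by (5) and an integration by parts. The term $q$ contributes at most $\eta^2$. This proves (16). The bound $|v|\le C_\lambda$ follows from Step 2. □

## 8 Conclusion

We now combine the results of Sections 3 and 7.

*Proof of Theorem 1.1.* Extend the functions of Proposition 3.3 periodically in $j$. Since $\Phi_1^-=\Phi_5^+=0$, the chain (2) consists of uncoupled copies of the cell, on the sites $5j+1,\dots,5j+5$.

Identify $\mathbb R^5/\mathbb R\mathbf 1$ with $\mathbb R^4$ through $z\mapsto\big(2(z_{i+1}-z_i)\big)_{i=1}^4$. Choose disjoint compact neighbourhoods $\mathcal K_i$ of $\Gamma_i$, and compact neighbourhoods $O_i$ of $\Gamma_i$ in the interior of $\mathcal K_i$. Take $\tau,R,\delta$ from Theorem 3.2, and decrease $\delta$ until $\mathcal K_i$ contains the $\delta$-neighbourhood of $O_i$. Theorem 7.1 then provides the force. None of $\tau$, $\mathcal K_i$, $\lambda$ depends on $\ell$.

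Let $\omega$ be $n$-periodic in $j$. On $5n$-periodic sequences, (15) is a system of the kind treated in Theorem 3.2. Apply that theorem to the array $\omega(-k,j)$. By (16), we obtain an $n\ell$-periodic solution of mean zero with the property stated in (a).

For a general $\omega$, we approximate by arrays that are periodic in $j$ and agree with $\omega$ for $|j|\le n$. The corresponding solutions are uniformly bounded, and so are all their derivatives, by parabolic regularity. A subsequence converges locally uniformly to a solution. Since the sets $\mathcal K_i$ are closed, this proves (a).

For (b), let $L=n\ell$. Consider the values at $t=0$ of all $L$-periodic solutions on $\mathbb R^2$ with mean zero and $|u|\le C\varepsilon$. They form a compact invariant set. For every $k$, this set contains $2^{nk}$ points whose orbits are pairwise separated at one of the times $0,T,\dots,(k-1)T$. The separation is by a distance independent of $k$, because $\mathcal K_0$ and $\mathcal K_1$ are disjoint and compact. Hence

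$$h_{\rm top}\ge\frac{n\log2}{T}=\frac{\log2}{5\tau}\,\varepsilon^3L .\qquad\square$$

The solutions in (a) form a set that is compact for locally uniform convergence and invariant under $t\mapsto t+T$ and $x\mapsto x+\ell$. It has the full two-dimensional shift as a factor. In particular, the entropy per unit length and unit time, as studied in [5, 6], is at least $\log2/(T\ell)$. Linear growth in $L$ is the right order, since for uniformly bounded solutions the usual trace estimates [20] bound the sum of the positive Lyapunov exponents by a constant times $L$.

Two limitations remain. First, the chaotic solutions lie close to the unstable zero state, and we make no claim about typical initial data. Second, our lower bound on the entropy density is proportional to the cube of the size of the force, so it gives no information in the limit $f\to0$. For the unforced equation, the wells and the carrier wave would have to be supplied by a steady state of the equation itself. Finding such a state, and validating its spectrum by methods like those of [1], seems a natural next step.

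## References

[1] J. B. van den Berg and E. Queirolo. Rigorous validation of a Hopf bifurcation in the Kuramoto–Sivashinsky PDE. *Commun. Nonlinear Sci. Numer. Simul.* 108 (2022). arXiv:2009.13597.

[2] C. Bonatti and L. J. Díaz. Persistent nonhyperbolic transitive diffeomorphisms. *Ann. of Math.* 143 (1996).

[3] L. A. Bunimovich and Ya. G. Sinai. Spacetime chaos in coupled map lattices. *Nonlinearity* 1 (1988).

[4] M. Cadiot. The Navier–Stokes equations are chaotic. arXiv:2612.09214 (2026).

[5] P. Collet and J.-P. Eckmann. The definition and measurement of the topological entropy per unit volume in parabolic PDEs. *Nonlinearity* 12 (1999).

[6] P. Collet and J.-P. Eckmann. Extensive properties of the complex Ginzburg–Landau equation. *Comm. Math. Phys.* 200 (1999).

[7] P. Coullet. Commensurate-incommensurate transition in nonequilibrium systems. *Phys. Rev. Lett.* 56 (1986).

[8] J.-Ll. Figueras and R. de la Llave. Numerical computations and computer assisted proofs of periodic orbits of the Kuramoto–Sivashinsky equation. *SIAM J. Appl. Dyn. Syst.* 16 (2017).

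[9] B. Fiedler and P. Poláčik. Complicated dynamics of scalar reaction diffusion equations with a nonlocal term. *Proc. Roy. Soc. Edinburgh Sect. A* 115 (1990).

[10] M. I. Freidlin and A. D. Wentzell. *Random Perturbations of Dynamical Systems*. Springer, 1984.

[11] M. Goldman, M. Josien and F. Otto. New bounds for the inhomogenous Burgers and the Kuramoto–Sivashinsky equations. *Comm. Partial Differential Equations* 40 (2015).

[12] J. Guckenheimer and P. Holmes. *Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields*. Springer, 1983.

[13] B. Ingimarson, I. Kukavica and Q. Xu. An $L^{5/6}$ bound for the periodic Kuramoto–Sivashinsky equation. arXiv:2611.04134 (2026).

[14] P. Manneville. Liapounov exponents for the Kuramoto–Sivashinsky model. In *Macroscopic Modelling of Turbulent Flows*, Lecture Notes in Physics 230. Springer, 1985.

[15] P. C. Matthews and S. M. Cox. One-dimensional pattern formation with Galilean invariance near a stationary bifurcation. *Phys. Rev. E* 62 (2000).

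[16] A. Mielke and S. Zelik. Multi-pulse evolution and space-time chaos in dissipative systems. *Mem. Amer. Math. Soc.* 198 (2009).

[17] F. Otto. Optimal bounds on the Kuramoto–Sivashinsky equation. *J. Funct. Anal.* 257 (2009).

[18] P. Poláčik. High-dimensional ω-limit sets and chaos in scalar parabolic equations. *J. Differential Equations* 119 (1995).

[19] L. P. Shilnikov. On a Poincaré–Birkhoff problem. *Math. USSR-Sb.* 3 (1967).

[20] R. Temam. *Infinite-Dimensional Dynamical Systems in Mechanics and Physics*, 2nd edition. Springer, 1997.

[21] D. Turaev and S. Zelik. Analytical proof of space-time chaos in Ginzburg–Landau equations. *Discrete Contin. Dyn. Syst.* 28 (2010).

[22] S. A. Vakulenko. Dissipative systems generating any structurally stable chaos. *Adv. Differential Equations* 5 (2000).

[23] D. Wilczak and P. Zgliczyński. A geometric method for infinite-dimensional chaos: symbolic dynamics for the Kuramoto–Sivashinsky PDE on the line. *J. Differential Equations* 269 (2020).

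[24] P. Zgliczyński. Rigorous numerics for dissipative partial differential equations II. Periodic orbit for the Kuramoto–Sivashinsky PDE, a computer-assisted proof. *Found. Comput. Math.* 4 (2004).
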